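\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\def\PP{{\mathbb P}}
\def\ZZ{{\mathbb Z}}
\def\FF{{\mathbb F}}
\def\O{{\mathcal O}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\N{{\mathcal N}}
\def\X{{\mathcal X}}
\def\hX{\widehat{X}}
\def\hV{\widehat{V}}
\def\oZ{\overline{Z}}
\def\Num{\operatorname{Num}}
\def\Proj{\operatorname{Proj}}
\def\Sym{\operatorname{Sym}}

\begin{document}

\title[Enriques-Fano threefolds in arbitrary characteristic]{On the extension of genus one pencils and \\ the genus of Enriques-Fano threefolds \\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study normal projective threefolds, other than cones, that contain a smooth Enriques surface as an ample Cartier divisor, by extending to the threefold the genus one pencils of the surface. The technique works in every characteristic, including two. We prove that the minimal degree $\phi$ of a half-fiber is at most $4$, that the genus satisfies $g \leq 17-(4-\phi)^2$ and that $g \neq 14, 15$. In every characteristic the bound is attained for each $\phi$, and all the genera $2, \ldots, 13, 16, 17$ occur. In characteristic different from two there is exactly one such threefold of genus $16$ and exactly one of genus $17$.
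\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

It is a classical problem to decide which polarized surfaces are hyperplane sections, or more generally ample divisors, of a threefold that is not a cone. Over the complex numbers two methods have been especially successful for surfaces of Kodaira dimension zero. One runs the Minimal Model Program on the threefold. The other bounds the cohomology of the normal or tangent bundle of the surface and applies the theorem of Zak and L'vovsky (see \cite{lo} for a survey). Both use vanishing and Bertini theorems that can fail in positive characteristic. For Enriques surfaces in characteristic two there is the further difficulty that the canonical double cover can be inseparable and nonnormal, and that genus one pencils can be quasi-elliptic.

We work over an algebraically closed field $k$ of any characteristic $p \geq 0$. Let $S$ be an ample Cartier divisor on a normal projective threefold $X$. We write $H$ for $\O_X(S)$ and for all its restrictions and pull-backs. We say that $X$ is a {\it cone} over $S$ if $X = \Proj \big(\bigoplus_n H^0(S,nH)\big)[x]$, where $x$ has degree one and $S = \{x=0\}$. Our main tool is the following criterion.

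\begin{prop}
\label{key}
Let $S$ be a smooth Enriques surface that is an ample Cartier divisor on a normal projective threefold $X$. Suppose that $S$ has a half-fiber $E$ with $H.E \geq 5$ and
\begin{equation}
\label{hyp}
H^1(S,nH-2E) = H^1(S,nH-2E+K_S) = 0 \quad \mbox{for all } n \geq 1.
\end{equation}
Then $X$ is a cone over $S$.
\end{prop}

We apply it to the following class of varieties, defined as in \cite{pr, cdgk}.

\begin{defn}
An {\bf Enriques-Fano threefold} is a normal projective threefold $X$ with an ample Cartier divisor $S$ that is a smooth Enriques surface, such that $X$ is not a cone over $S$. Its {\bf genus} $g$ is defined by $S^3 = 2g-2$, and we set
\[ \phi = \min \{ H.E \; : \; E \mbox{ is a half-fiber on } S \}. \]
\end{defn}

Let us recall what is known over the complex numbers. The subject goes back to Fano and was taken up by Conte and Murre \cite{cm}. By the work of Bayle, Sano and Minagawa \cite{ba, sa, mi}, the genera of the threefolds with terminal singularities are $2, \ldots, 10$ and $13$. For arbitrary singularities, the bound $g \leq 17$ is due to Knutsen, Lopez and Mu\~noz \cite{klm}, for hyperplane sections, and to Prokhorov \cite{pr}, who also showed that there is exactly one threefold of genus $17$. Karzhemanov \cite{ka} studied the case in which the anticanonical morphism of the canonical double cover is not an embedding. Ciliberto, Dedieu, Galati and Knutsen \cite{cdgk} listed the possible very ample $H$ when $S$ contains no smooth rational curve. The examples recorded in \cite{ma} have $g \leq 10$, $g = 13$ or $g = 17$. We are not aware of any previous bound on $g$ in positive characteristic.

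Our main result removes the hypothesis on the characteristic and sharpens the bound.

\begin{thm}
\label{main}
Let $X$ be an Enriques-Fano threefold of genus $g$ over an algebraically closed field of any characteristic. Then
\[ \phi \leq 4, \qquad g \leq 17-(4-\phi)^2 \qquad \mbox{and} \qquad g \neq 14, 15. \]
\end{thm}

Thus $g \leq 8, 13, 16, 17$ for $\phi = 1, 2, 3, 4$ respectively. The theorem is optimal.

\begin{prop}
\label{examples}
Over every algebraically closed field there are rational Enriques-Fano threefolds of each genus $g \in \{2, \ldots, 13, 16, 17\}$, and for each $\phi \in \{1,2,3,4\}$ there is one with $g = 17-(4-\phi)^2$.
\end{prop}

In the two largest genera we can say more.

\begin{prop}
\label{top}
Let $X$ be an Enriques-Fano threefold of genus $16$ or $17$. Then $S$ has a half-fiber $E$ and a curve $R$ with $E.R = 1$ such that
\begin{itemize}
\item[(a)] if $g = 16$, then $R$ is a $(-2)$-curve and $H \equiv 8E+3R$;
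\item[(b)] if $g = 17$, then $R$ is a half-fiber and $H \equiv 4E+4R$.
\end{itemize}
If $p \neq 2$, then in each case $X$ is unique up to isomorphism.
\end{prop}

In the projective setting of \cite{klm} we obtain

\begin{cor}
\label{embedded}
Let $X \subset \PP^r_k$ be an integral threefold having a smooth Enriques surface $S$ as a hyperplane section. If $X$ is not a projective cone over $S$, then its sectional genus is at most $17$ and different from $14$ and $15$. The value $17$ is attained in every characteristic.
\end{cor}

We do not classify the threefolds of genus $g \leq 13$, and we make no uniqueness claim when $p = 2$.

The proof goes as follows. After the preliminaries of Section \ref{basic}, we show in Section \ref{extend} that, under \eqref{hyp}, the canonical double cover and the pencil $|2E|$ extend to the formal neighborhood of $S$. The generic fiber of the extended pencil is a surface of degree $2H.E$ and sectional genus one, and $X$ is a cone as soon as this surface is. Del Pezzo surfaces have degree at most $9$, and this leads to Proposition \ref{key} in Section \ref{large}. In Section \ref{case3} we find a suitable half-fiber when $\phi \geq 3$; in general it is not one of minimal degree. In Sections \ref{case2} and \ref{case1} we treat $\phi \leq 2$ through the equations of the fibration. Theorem \ref{main} and Proposition \ref{top} are proved in Section \ref{proofs}, and the examples are constructed in Section \ref{new}.

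Several ideas have earlier sources. Extending a morphism from an ample divisor goes back to Sommese \cite{so} and Fujita \cite{fu}. The nonnormal surfaces met in Section \ref{large} are among those classified by Reid \cite{re}. Equations in scrolls were used to study extensions of tetragonal curves by Stevens \cite{st}. Our examples start from Prokhorov's threefold of genus $17$ and from degenerations of it and of Fano's threefold of genus $13$, and we lower the genus by blowing up curves of $S$, as in \cite{klm, cdgk}.

\section{Basic results on Enriques surfaces}
\label{basic}

Let $S$ be an Enriques surface and $H$ an ample line bundle on it, with $H^2 = 2g-2$. We denote numerical equivalence by $\equiv$. The following facts hold in every characteristic.

\smallskip
(E1) $\Num S \cong U \oplus E_8(-1)$ and $\chi(M) = \frac12 M^2+1$. If $M$ is nef and big, then $H^1(M) = H^1(-M) = 0$ \cite[Thm.2.5.1, Thm.1.5.1 and Cor.1.5.1]{cd}.

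(E2) A nef primitive class of square zero is the class of a {\it half-fiber} $E$. We have $h^0(E) = h^0(E+K_S) = 1$ and $\omega_E \cong \O_E$. The system $|2E|$ is a base-point free pencil, whose generic fiber is regular, geometrically integral and of arithmetic genus one \cite[Ch.III, \S 1 and Ch.V, \S 7]{cd}.

(E3) There is a torsor $\pi : Y \to S$ under a group scheme $G$ of order two, where $Y$ is an integral Gorenstein surface with $\omega_Y \cong \pi^*\omega_S \cong \O_Y$ and $H^1(\O_Y) = 0$, and $\pi_*\O_Y/\O_S \cong \omega_S$. Either $G = \ZZ/2$, or $p = 2$ and $G = \mu_2$ or $\alpha_2$. If $G = \mu_2$ the torsor is defined by $\omega_S^2 \cong \O_S$. If $G = \alpha_2$, then $\omega_S \cong \O_S$, and $H^1(\O_S)$ is one-dimensional and killed by Frobenius \cite[\S 3]{bm}, \cite[\S 1]{li}.

(E4) The nef cone is a fundamental chamber for the action, on the positive cone, of the group generated by the reflections in the $(-2)$-curves \cite[Ch.III, \S 2]{cd}.
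\smallskip

We call {\it nodal roots} the images of the classes of $(-2)$-curves under this group. By (E4), no nodal root is orthogonal to $H$. Those with $H.\Delta > 0$ are called {\it positive}. They are nonnegative on the nef cone, and the reflection in a $(-2)$-curve $R$ permutes the positive nodal roots other than $R$. The set of nodal roots is stable under the reflection in any of its elements.

The next notion and lemma are a variant of the vanishing theorem of \cite{kl}.

\begin{defn}
A class $M$ is {\bf admissible} if $M^2 \geq 0$, $H.M > 0$, $M$ is primitive in case $M^2 = 0$, and $M.\Delta \geq -1$ for every positive nodal root $\Delta$.
\end{defn}

\begin{lemma}
\label{van}
If $M$ is admissible, then $H^1(S,M+nH) = 0$ and $H^1(Y,\pm\pi^*(M+nH)) = 0$ for all $n \geq 0$. In particular \eqref{hyp} holds if $H-2E$ is admissible.
\end{lemma}

\begin{proof}
As $M+nH$ is admissible, we can take $n = 0$. By Riemann-Roch $M$ is effective. If $M$ is nef, then $H^1(M) = 0$ by (E1) and (E2). Otherwise $M.R = -1$ for a $(-2)$-curve $R$. Then $H^1(M) \cong H^1(M-R)$, and $M-R$, being the reflection of $M$, is admissible by (E4). We conclude by induction on $H.M$. The same applies to $M+K_S$, so the assertion on $Y$ follows from (E3) and duality.
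\end{proof}

Fix a half-fiber $E$ and call $M.E$ the {\it level} of a class $M$. Given an isotropic class $E_0$ of level one, we have $\Num S = \ZZ E \oplus \ZZ E_0 \oplus E_8(-1)$. We denote by $\langle\, ,\rangle$ the positive definite form on $E_8$. The {\it center} of $M = aE+lE_0+v$, with $l > 0$, is $c(M) = v/l$. A direct computation gives, for classes of levels $l, l' > 0$,
\begin{equation}
\label{prod}
M.M' = \frac{l'}{2l}M^2+\frac{l}{2l'}(M')^2+\frac{ll'}{2}|c(M)-c(M')|^2.
\end{equation}
The isotropic classes of level one are the $E_{\lambda} = \frac12|\lambda|^2E+E_0+\lambda$, for $\lambda \in E_8$. We have $E_{\lambda}.E_{\mu} = \frac12|\lambda-\mu|^2$. If $R$ is a $(-2)$-curve of level $m > 0$, then $E_{\lambda}.R \geq -1/m$ by \eqref{prod}, with equality only if $c(R) = \lambda$. Hence
\begin{equation}
\label{notnef}
\mbox{if $R$ is a $(-2)$-curve with $E_{\lambda}.R < 0$, then $E.R = 0$ or $R \equiv E_{\lambda}-E$.}
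\end{equation}

\begin{lemma}
\label{normal}
Let $E$ be a half-fiber with $H.E = \phi$. Choose $E_0$ of minimal degree among the isotropic classes of level one, and nef if this is possible. Write $H \equiv aE+\phi E_0+v$, so that
\begin{equation}
\label{degrees}
H^2 = 2\phi a-|v|^2 \quad \mbox{and} \quad H.E_{\lambda} = a+\tfrac12\phi|\lambda|^2-\langle \lambda,v \rangle.
\end{equation}
Then $|v| \leq \phi \leq a$ and $\phi^2 \leq H^2$. If $E_0$ is not nef, then $a > \phi$, $E_0-E$ is the class of a $(-2)$-curve, and $\langle \lambda,v \rangle \leq \phi-1$ for every root $\lambda$ of $E_8$.
\end{lemma}

\begin{proof}
By \eqref{degrees}, $0$ is a point of $E_8$ nearest to $v/\phi$. As $E_8$ has covering radius $1$, we get $|v| \leq \phi$. An effective isotropic class can be made nef by reflections that lower its degree. Hence $a \geq \phi$, strictly if $E_0$ is not nef, and $H^2 \geq \phi^2$.

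Suppose that $E_{\lambda}$ has minimal degree and is not nef. It is not negative on a $(-2)$-curve of level zero, since the reflection would lower its degree. So $E_{\lambda}-E$ is a $(-2)$-curve by \eqref{notnef}. Now let $E_0$ be not nef and let $\lambda$ be a root with $\langle \lambda,v \rangle \geq \phi$. Then $E_{\lambda}$ also has minimal degree, and it is not nef by our choice. We get two irreducible curves with $(E_0-E).(E_{\lambda}-E) = -1$, a contradiction.
\end{proof}

\begin{lemma}
\label{adm}
Let $E$ be a half-fiber and $M$ a class with $M.\Delta \geq -1$ for all positive nodal roots $\Delta$ of level zero. Then $M$ is admissible in each of the following cases:
\begin{itemize}
\item[(i)] $M.E = 1$ and $M^2 \geq 0$;
\item[(ii)] $M.E = 2$ and $M^2 > 0$;
\item[(iii)] $M = H-2E$ and $H.E = \phi \geq 5$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $l = M.E$ and let $\Delta$ be a nodal root of level $m \geq 1$. By \eqref{prod} we have $M.\Delta \geq \frac{m}{2l}M^2-\frac{l}{m}$, and this exceeds $-2$ in cases (i) and (ii). In case (iii) we have $M^2 \geq \phi(\phi-4) > 0$. If $m = 1$, then $M.\Delta = H.\Delta-2 \geq -1$. If $m \geq 2$, then $M.\Delta \geq \phi-4-\phi/2 > -2$.
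\end{proof}

Given a half-fiber $E$, set $F = \pi^*E$. Then $h^0(F) = 2$ by (E2) and (E3). As $\O_F(F) \cong \O_F$ and $H^1(\O_Y) = 0$, the pencil $|F|$ has no base points and defines a $G$-equivariant morphism
\[ f : Y \longrightarrow \PP^1. \]
Since $H^0(F)^G = H^0(E)$ is a line, $G$ acts nontrivially on $\PP^1$. Therefore the function field $k(u)$ of $\PP^1$ is a $G$-torsor over $k(u)^G = k(t)$. The induced map $S \to \PP^1/G$ is the one defined by $|2E|$. If $\Phi$ is its generic fiber, the generic fiber of $f$ is $\Phi \otimes_{k(t)} k(u)$. In particular $f_*\O_Y = \O_{\PP^1}$.

\begin{lemma}
\label{bpf}
If $H^2 \geq 4$, then $H$ is globally generated on $Y$.
\end{lemma}

\begin{proof}
If $\phi \geq 2$ this already holds on $S$ \cite[Thm.4.4.1]{cd}. Let $H.E = 1$. Then $H^1(Y,H-F) = 0$ by Lemmas \ref{van} and \ref{adm}, so it is enough to consider each fiber $C$ of $f$. Over a point not fixed by $G$, the curve $C$ is isomorphic to a nonmultiple fiber of $|2E|$. This has degree two, so it is reduced with at most two components, and $H$ has no base points on it.

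Over a fixed point we have $C = \pi^{-1}(E')$, where $E'$ is an integral half-fiber and $H_{|E'} \cong \O_{E'}(e)$ for a smooth point $e$. The base scheme of $|H_{|C}|$ is a $G$-stable subscheme of the torsor $\pi^{-1}(e)$, so it is empty or the whole of it. In the second case $2 \leq h^0(H_{|C}) = h^0(\O_C)$, contradicting $H^1(Y,-F) = 0$.
\end{proof}

\section{Extension of a genus one pencil}
\label{extend}

From now until Section \ref{proofs}, $S$ is an ample Cartier divisor on a normal projective threefold $X$, with equation $x \in H^0(X,H)$. Note that $X$ is smooth along $S$. Let $S_n$ be the divisor $(n+1)S$ and let $\hX$ be the formal completion of $X$ along $S$. By the lemma of Enriques-Severi-Zariski,
\[ \Gamma_X := \bigoplus_n H^0(X,nH) = \bigoplus_n H^0(\hX,nH). \]
Since $H^1(S,-nH) = 0$ for $n \geq 1$, a trivialization on $S$ of a line bundle on $\hX$ extends to $\hX$.

\begin{lemma}
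The torsor $Y \to S$ extends to a $G$-torsor $\hV \to \hX$.
\end{lemma}

\begin{proof}
This is clear for $G = \ZZ/2$. For $G = \mu_2$ we use the line bundle $\omega_X(S)$, whose square is trivial on $\hX$.

Let $G = \alpha_2$. As $H^0(\O_{S_n}) = k$, the $\alpha_2$-torsors on $S_n$ have no nontrivial automorphisms and are classified by the kernel of Frobenius on $H^1(\O_{S_n})$. This space injects into $H^1(\O_S)$, so we only need to show that it is nonzero. Suppose that $H^1(\O_{S_n}) = 0$ for some $n \geq 1$. Since $\omega_X(S)$ is trivial on $\hX$, we have $\omega_{S_n} \cong \O_{S_n}(nH)$, whence $H^1(\O_{S_n}(nH)) = 0$. By the exact sequence
\[ 0 \longrightarrow \O_{S_n} \longrightarrow \O_{S_{2n}}(nH) \longrightarrow \O_{S_{n-1}}(nH) \longrightarrow 0, \]
every section of $\O_{S_{n-1}}(nH)$ lifts to $S_{2n}$, hence to $S_n$. But then
\[ 0 \longrightarrow \O_S \longrightarrow \O_{S_n}(nH) \longrightarrow \O_{S_{n-1}}(nH) \longrightarrow 0 \]
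gives $H^1(\O_S) = 0$, a contradiction.
\end{proof}

Set $\Gamma_V = \bigoplus_n H^0(\hV,nH)$. Then $\Gamma_V^G = \Gamma_X$, and trace and norm show that $\Gamma_V$ is integral over $\Gamma_X$. As $H^1(Y,nH) = 0$ for all $n \in \ZZ$, we have
\begin{equation}
\label{modx}
\Gamma_V/(x) = \bigoplus_n H^0(Y,nH).
\end{equation}

\begin{lemma}
\label{maps}
Let $h : Y \to T$ be an equivariant morphism to a smooth $G$-variety. If $H^i(Y,h^*T_T(-nH)) = 0$ for $i = 0, 1$ and all $n \geq 1$, then $h$ extends uniquely to $\hV$, and the extension is equivariant.
\end{lemma}

\begin{proof}
The groups with $i = 1$ contain the successive obstructions, and those with $i = 0$ parametrize the successive extensions. The same uniqueness holds on $G \times \hV$, and this gives the equivariance.
\end{proof}

{\it In the rest of this section we assume that $H^2 \geq 4$ and that $E$ is a half-fiber satisfying \eqref{hyp}.} Then $H^1(Y,nH-2F) = 0$ for $n \geq 1$. By duality and Lemma \ref{maps}, $f$ extends to an equivariant morphism $f : \hV \to \PP^1$. Define the $G$-equivariant sheaves
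\[ \A_n = f_*\O_{\hV}(nH), \qquad \B_n = f_*\O_Y(nH). \]
Both vanish for $n < 0$. For $n \geq 1$ we have $H^1(\B_n(-2)) \subseteq H^1(Y,nH-2F) = 0$, so $\B_n$ is an ample vector bundle. By Riemann-Roch,
\begin{equation}
\label{rkdeg}
\operatorname{rk} \B_n = 2nH.E, \qquad \deg \B_n = 2n^2(g-1)+2-2nH.E.
\end{equation}
As $\B_n$ is globally generated for $n \geq 0$, \eqref{modx} gives exact sequences
\begin{equation}
\label{AB}
0 \longrightarrow \A_{n-1} \stackrel{x}{\longrightarrow} \A_n \longrightarrow \B_n \longrightarrow 0.
\end{equation}
Hence $\A_0 = \O_{\PP^1}$ and all the $\A_n$ are globally generated vector bundles. We denote by $\A_n^{\geq m}$ the sum of the summands of degree at least $m$ of $\A_n$. It is the image of $H^0(\A_n(-m)) \otimes \O(m)$, so it is $G$-stable.

Let $A'$ be the generic stalk of $\bigoplus \A_n$ and let $A = (A')^G$. By descent $A' = A \otimes_{k(t)} k(u)$ and $A/(x) = \bigoplus H^0(\Phi,nH)$. It follows that $A$ is a finitely generated, geometrically integral, Cohen-Macaulay $k(t)$-algebra. The surface
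\[ Z = \Proj A \]
contains $\Phi$ as an ample Cartier divisor. So it is regular off a finite set disjoint from $\Phi$, hence normal. Fix an algebraic closure $\Omega$ of $k(u)$ and set $\oZ = Z \otimes_{k(t)} \Omega$. We say that $P \in \oZ(\Omega)$ is {\it bad} if $Z$ is not regular at the image of $P$. A singular point of $\oZ$ that is rational over $k(t)$ is bad.

The next lemma is where we use that $X$ has only finitely many singular points.

\begin{lemma}
\label{bad}
If $P$ is a bad point, then $\A_1 = \O x \oplus \A_1^{\geq 1}$, where $\A_1^{\geq 1} \cong \B_1$ vanishes at $P$.
\end{lemma}

\begin{proof}
We first compare $Z$ with $X$. Let $D \subset \PP^1$ be the divisor of poles of $t$. It has degree two and $\A_1^{\geq 1} \neq 0$, so some nonzero section of $\A_2$ vanishes on $D$. Its norm is a nonzero homogeneous $w \in \Gamma_X$ vanishing on $D$. Then $tw \in \Gamma_X$, and every homogeneous element of $A$ lands in $\Gamma_X$ after multiplication by a nonzero polynomial in $t$ and a power of $w$. Therefore
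\begin{equation}
\label{frac}
\mbox{$A$ and $\Gamma_X$ have the same field of fractions.}
\end{equation}
In particular $t \in k(X)$. At each point $s \in S$, either $t$ or $1/t$ lies in $\widehat{\O}_{X,s} \cap k(X) = \O_{X,s}$. Thus the open set $X^{\circ}$ where $X$ is smooth and $t$ defines a morphism to $\PP^1$ contains $S$. As $S$ is ample, $X \setminus X^{\circ}$ is finite.

Since $\Gamma_V$ spans $A'$ over $k(u)$, the ring $\O(Z \setminus \Phi)$ is integral over its subring generated by $k(t)$ and $\O(X \setminus S)$. By \eqref{frac} the two rings are birational. Over $X^{\circ}$ the local rings of this subring are local rings of $X$. They are regular, so they are also the local rings of $Z$. Hence the image of $P$ in $X \setminus S$ belongs to the finite set $X \setminus X^{\circ}$, and all functions in $\O(X \setminus S)$ take at $P$ a value in $k$.

By integrality, the same holds for $s/x$ for every $s \in H^0(\A_1)$. As $\A_1$ is globally generated, $s \mapsto (s/x)(P)$ defines a homomorphism $\A_1 \to \O_{\PP^1}$ that splits \eqref{AB}. Its kernel is isomorphic to the ample bundle $\B_1$, so it is $\A_1^{\geq 1}$.
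\end{proof}

\begin{lemma}
\label{cone}
Suppose that $A'$ is a polynomial ring $C[x]$ over a $G$-stable graded $k(u)$-subalgebra $C$. Then $X$ is a cone over $S$.
\end{lemma}

\begin{proof}
We have $A = C^G[x]$, so $Z$ is a cone over the genus one curve $\Phi$, and its vertex is a bad point. By Lemma \ref{bad}, $H^0(\A_1)$ is spanned by $x$ and by elements of $C$. So the $k$-algebra $\Gamma'$ generated by $H^0(\A_1)$ is homogeneous for the grading of $A'$ by the degree in $x$. The same then holds for its integral closure $\Gamma''$ in $A'$, and for $\Gamma'' \cap A$.

By Lemma \ref{bpf} and \eqref{modx}, $\Gamma_V$ is finite over $\Gamma'$. It is also integral over the normal ring $\Gamma_X$. Hence $\Gamma'' \cap A = \Gamma_X$ by \eqref{frac}. Finally $\Gamma_X/(x)$ injects into $A/(x)$, so if $c \in C^G$ and $cx^j \in \Gamma_X$, then $c \in \Gamma_X$. We get $\Gamma_X = (\Gamma_X \cap C)[x]$. The ring $\Gamma_X \cap C \cong \Gamma_X/(x)$ is then normal, so it equals $\bigoplus H^0(S,nH)$.
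\end{proof}

\section{Half-fibers of degree at least five}
\label{large}

\begin{proof}[Proof of Proposition {\rm \ref{key}}]
By \eqref{hyp} we have $\chi(H-2E) \geq 0$, whence $H^2 \geq 18$ and Section \ref{extend} applies. Let $d = 2H.E \geq 10$. The ring $A/(x)$ is generated in degree one, hence so is $A$. Thus $\oZ \subset \PP^d$ is an integral nondegenerate surface of degree $d$, whose general hyperplane section $\Theta$ is integral of arithmetic genus one.

Let $\X \subset \PP^1 \times \PP^d$ be the closure of $Z$. It is a threefold over $k$, and $\oZ$ is the fiber of $\X_{\Omega}$ over the point $t \in \PP^1(\Omega)$. As $k$ is perfect,
\begin{equation}
\label{smooth}
\mbox{$\X_{\Omega}$ is smooth of dimension $3$ at every point of $\oZ$ that is not bad.}
\end{equation}

It suffices to show that $\oZ$ is a cone. Indeed, the tangent space at the vertex then has dimension $d > 3$, so the vertex is bad. By Lemma \ref{bad}, the linear forms vanishing there are spanned by $\A_1^{\geq 1}$, and Lemma \ref{cone} applies to the algebra that they generate. So we assume that $\oZ$ is not a cone and look for a contradiction.

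Let $\nu : Z^{\nu} \to \oZ$ be the normalization and $\widetilde{Z}$ the minimal resolution of $Z^{\nu}$. The map $\nu$ is bijective, because $Z$ stays normal over the separable closure of $k(t)$, over which $\Omega$ is purely inseparable. If $\Theta$ is singular, it has exactly one singular point, which is double. In that case the one-dimensional part of the singular locus of $\oZ$ is a line $\ell$. Moreover $\nu^{-1}(\Theta) \to \Theta$ is then a birational map of integral curves that is not an isomorphism, so it is the normalization. In all cases the pull-back of $\Theta$ to $\widetilde{Z}$ is a smooth curve of genus $q \leq 1$.

If $K_{\widetilde{Z}}+H$ is nef, then $q = 1$ and $K_{\widetilde{Z}} \equiv -H$ by the Hodge index theorem. This gives the contradiction $d = K_{\widetilde{Z}}^2 \leq 9$. So $K_{\widetilde{Z}}+H$ is negative on an extremal ray. This ray is not spanned by a $(-1)$-curve, as the resolution is minimal, and $\widetilde{Z} \neq \PP^2$, as $d > 4$. Hence $\widetilde{Z} = \PP(\mathcal{E})$ with tautological bundle $H$, where $\mathcal{E}$ is globally generated of rank two and degree $d$ on a curve of genus $q$.

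If $q = 1$, then $h^0(\mathcal{E}) \geq d+1$ gives $h^1(\mathcal{E}) > 0$. So there is a nonzero map $\mathcal{E} \to \O$, which is surjective by global generation. The corresponding section is contracted and $\oZ$ is a cone. Therefore $q = 0$, $Z^{\nu}$ is a smooth rational normal scroll $S(b,d-b) \subset \PP^{d+1}$ with $1 \leq b \leq d-b$, and $\nu$ is the projection from a point outside it.

The scheme $\nu^{-1}(\ell)$ lies in a plane and has degree two over the general point of $\ell$. Its one-dimensional part is therefore a conic, which is irreducible as $\nu$ is bijective. It is not a double line, since a plane tangent to the scroll along a line would force that line to have self-intersection $1$. An irreducible curve on the scroll, other than the rulings and the negative section, has degree at least $d-b \geq 5$. So the conic is the negative section and $b = 2$. As it maps bijectively and with degree two onto $\ell$, we have $p = 2$, and the map is $(1:s:s^2) \mapsto (1:s^2)$. In suitable coordinates over $\Omega$, the surface $\oZ$ is thus parametrized by
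\[ (1:\zeta:y_0:\ldots:y_{d-2}) = (1:s^2:r:rs:\ldots:rs^{d-2}), \]
and $\ell = \{y_0 = \ldots = y_{d-2} = 0\}$. In particular $y_{j+2} = \zeta y_j$ on $\oZ$.

We now let $\ell$ move with $t$. The $\Omega$-point $(t,\ell)$ of $\PP^1 \times \mathbb{G}(1,d)$ lies over the generic point of a curve $J$ defined over $k$, and the lines parametrized by $J$ lie on $\X$. Let $(\tau,\sigma)$ be a nonzero tangent vector to $J_{\Omega}$ at $(t,\ell)$, where $\sigma \in H^0(N_{\ell/\PP^d})$. For $P \in \ell$, the vector $(\tau,\sigma(P))$ is tangent to $\X_{\Omega}$. If $P$ is not bad, then $T_P\X_{\Omega} = T_P\oZ$ by \eqref{smooth}, since $\oZ$ is singular at $P$. Hence $\tau = 0$, and the components $\sigma_0, \ldots, \sigma_{d-2}$ of $\sigma$ satisfy $\sigma_{j+2} = \zeta\sigma_j$. They are polynomials in $\zeta$ of degree at most one. From $\sigma_4 = \zeta^2\sigma_0$ and $\sigma_5 = \zeta^2\sigma_1$ we get $\sigma = 0$, a contradiction.
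\end{proof}

\section{The case $\phi \geq 3$}
\label{case3}

\begin{prop}
\label{lattice}
Suppose that $\phi \geq 3$ and $g \geq 14$. Then there is a half-fiber $E'$ with $H.E' \geq 5$ and $H-2E'$ admissible, unless $H$ is as in Proposition {\rm \ref{top}(a)} or {\rm (b)}.
\end{prop}

\begin{proof}
We use the notation of Lemma \ref{normal}. If $\phi \geq 5$ we take $E' = E$, by Lemma \ref{adm}(iii). Let $\phi \in \{3,4\}$. We look for $E'$ among the $E_{\lambda}$.

{\it Step 1.} Fix $\lambda$ and set $\delta_{\mu} = H.E_{\lambda}-H.E_{\mu}$. Call $\mu$ {\it lower} if $\delta_{\mu} > 0$. Assume that
\begin{itemize}
\item[(A)] $E_{\lambda}.E_{\mu} = 1$ for every lower $\mu$;
\item[(B)] $(H-2E_{\lambda})^2 \geq 0$, with strict inequality if $\phi = 4$.
\end{itemize}
We claim that $E_{\lambda}$ is nef and $H-2E_{\lambda}$ is admissible, unless $N-E_{\lambda}$ is a nodal root for some $N$ in the set
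\[ \Sigma = \{E\} \cup \{ E_{\mu}+jE \; : \; \mu \mbox{ lower}, \ j \in \ZZ, \ 0 \leq j(\phi-2) \leq \delta_{\mu} \}. \]

Suppose that $E_{\lambda}.R = -i < 0$ for a $(-2)$-curve $R$. By \eqref{notnef}, either $R \equiv E_{\lambda}-E$ and we take $N = E$, or $R$ has level zero. In the second case $E_{\mu} = E_{\lambda}-iR$ is lower and $E_{\lambda}.E_{\mu} = i^2$. So $i = 1$ and we take $N = E_{\mu}$.

Suppose that $H-2E_{\lambda}$, which has level $\phi-2$, is not admissible. By Lemma \ref{adm} there is a nodal root $\Delta$ of level zero with $1 \leq H.\Delta \leq 2j$, where $j = E_{\lambda}.\Delta-1$. Then $E_{\mu} = E_{\lambda}+\Delta-jE$ is isotropic of level one, and $\delta_{\mu} = j\phi-H.\Delta \geq j(\phi-2) > 0$. We take $N = E_{\mu}+jE$. This proves the claim.

{\it Step 2.} Suppose that $E_0$ is nef and $a \geq 5$. For $\lambda = 0$ there is no lower $\mu$, and $(H-2E_0)^2 = 2(\phi-2)a-|v|^2 > 0$ as $|v| \leq \phi$. By the last paragraph of Step 1, $H-2E_0$ is admissible, and we take $E' = E_0$.

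If $a \leq 4$, then $H^2 \geq 26$ and \eqref{degrees} give $\phi = a = 4$ and $|v|^2 \leq 6$.

If $E_0$ is not nef, we move $v$ into the dominant chamber of $E_8$. Its product with the highest root is at most $\phi-1$, by Lemma \ref{normal}. The coefficients of that root are $2,2,3,3,4,4,5,6$. So $v$ is zero, or a fundamental weight of norm $2$ or $4$, or, only if $\phi = 4$, a fundamental weight of norm $6$ or $8$.

The Weyl group of $E_8$ is transitive on the primitive vectors of each of the norms $2, 4, 6, 8$. We can therefore assume that $v$ is in the table below, where the last two rows occur only for $\phi = 4$. We use the standard model of $E_8$, with orthonormal basis $\varepsilon_i$, and we set $\gamma = \frac12\sum\varepsilon_i$ and $\lambda_i = \varepsilon_1+\varepsilon_i$. In the last two columns the first entry refers to $\phi = 3$ and the second to $\phi = 4$.
{\small
\[ \begin{array}{c|c|c|c|l|c|c}
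v & |v|^2 & \Lambda & c & \mbox{lower } \mu \ [\delta_{\mu}] & \#\Sigma & (H-2E_{\lambda})^2 \\ \hline
0 & 0 & \lambda_2,\ldots,\lambda_8 & 0 & 0\ [\phi] & 5,\ 4 & 2a-12,\ 4a-16 \\
\gamma & 2 & \lambda_2,\ldots,\lambda_8 & 1 & 0\ [\phi-1],\ \gamma\ [1] & 6,\ 4 & 2a-10,\ 4a-14 \\
2\varepsilon_1 & 4 & \lambda_2,\ldots,\lambda_8 & 2 & 0\ [\phi-2] & 3,\ 3 & 2a-8,\ 4a-12 \\
\lambda_7+\lambda_8 & 6 & \lambda_2,\ldots,\lambda_6,\gamma & 2 & 0\ [2],\ \lambda_7\ [1],\ \lambda_8\ [1] & -,\ 5 & -,\ 4a-14 \\
2\varepsilon_1+\gamma & 8 & \lambda_2,\ldots,\lambda_8 & 3 & 0\ [1] & -,\ 2 & -,\ 4a-12
\end{array} \]}%
In each row $\Lambda$ is a set of roots with mutual products $1$ and with $\langle \lambda,v \rangle = c$. For $\lambda \in \Lambda$ we have $H.E_{\lambda} = a+\phi-c > a$. By \eqref{degrees}, a root $\mu$ is lower exactly when $\langle \mu,v \rangle > c$. No $\mu$ with $|\mu| \geq 2$ is lower, because
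\[ \tfrac12\phi|\mu|^2-\langle \mu,v \rangle \geq 2(\phi-|v|) \geq \phi-c \]
in every row. This gives the remaining columns and shows that (A) holds.

{\it Step 3.} From $H^2 \geq 26$ we get $a \geq 5$ if $\phi = 3$ and $a \geq 4$ if $\phi = 4$. So $H.E_{\lambda} \geq 5$, and (B) holds unless $v = 0$ and $(\phi,a) = (3,5)$ or $(4,4)$. In the first case $E_0$ is not nef, as the nef case was settled in Step 2, and we have Proposition \ref{top}(a) with $R \equiv E_0-E$. In the second case $E_0$ is nef by Lemma \ref{normal}, and we have Proposition \ref{top}(b) with $R \equiv E_0$.

In all the other cases Step 1 applies to every $\lambda \in \Lambda$, with the same set $\Sigma$, and $\#\Sigma < \#\Lambda$. If no $E_{\lambda}$ has the required properties, there are $N \in \Sigma$ and distinct $\lambda, \lambda' \in \Lambda$ such that $\Delta = N-E_{\lambda}$ and $\Delta' = N-E_{\lambda'}$ are nodal roots. As $(\Delta-\Delta')^2 = -2$, we have $\Delta.\Delta' = -1$. Then $E_{\lambda'}-E_{\lambda}$ is the reflection of $\Delta$ in $\Delta'$. It is thus a nodal root orthogonal to $H$, contradicting (E4).
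\end{proof}

\section{The case $\phi = 2$}
\label{case2}

\begin{prop}
\label{phi2}
If $\phi = 2$ and $g \geq 14$, then $X$ is a cone over $S$.
\end{prop}

\begin{proof}
We use the notation of Lemma \ref{normal}. By Lemma \ref{adm}(ii), $H-jE$ is admissible for all $j < (g-1)/2$. In particular Section \ref{extend} applies to $E$. Write
\[ \B_1 = \bigoplus_{i=1}^4 \O(e_i), \qquad \A_1 = \bigoplus_{i=1}^5 \O(d_i), \]
with nonincreasing degrees. By \eqref{rkdeg} and \eqref{AB} we have $\sum d_i = \sum e_i = 2g-4$ and $d_1 \leq e_1$. We claim that
\begin{equation}
\label{ebounds}
e_1 \leq \frac{g+3}{2}, \qquad e_4 \geq \frac{g-5}{2}.
\end{equation}
The second inequality follows from $H^1(\B_1(-j)) = 0$ for $j = \lceil (g-3)/2 \rceil$. For the first, note that $H-e_1F$ is effective on $Y$. If $E_0$ is nef, then $e_1 \leq a \leq (g+1)/2$. Otherwise Lemma \ref{normal} gives $v = 0$ and shows that $E+E_0$ is nef, whence $e_1 \leq a+2 = (g+3)/2$.

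The curve $\Phi$ is a complete intersection of two quadrics. So $\Sym^2\B_1 \to \B_2$ is generically surjective, with kernel $\O(b_1) \oplus \O(b_2)$, where $b_1 \geq b_2$ and
\begin{equation}
\label{bsum}
b_1+b_2 \geq 5(2g-4)-(8g-14) = 2g-6 = \sum d_i-2.
\end{equation}
By \eqref{AB} and the snake lemma, this is also the kernel of $\Sym^2\A_1 \to \A_2$. Therefore $A' = k(u)[y_1,\ldots,y_5]/(Q_1,Q_2)$, where $y_i$ spans $\O(d_i)$, and $y_iy_j$ can occur in $Q_l$ only if $d_i+d_j \geq b_l$. Since $\oZ$ is integral of degree four, $Q_1$ is not divisible by $y_1$, $Q_1$ is not a form in $y_1, y_2$ alone, and $\oZ$ does not contain the plane $y_1 = y_2 = 0$. These three facts give
\begin{equation}
\label{int}
b_1 \leq 2d_2, \qquad b_1 \leq d_1+d_3, \qquad b_2 \leq 2d_3.
\end{equation}

Suppose that $b_1 \leq d_1+d_5$. Then \eqref{bsum} and $b_2 \leq 2d_3$ give $d_2+d_4 \leq d_3+2$, whence $d_5 \leq d_4 \leq 2$. So $2g-6 \leq 2b_1 \leq 2e_1+4 \leq g+7$, contradicting $g \geq 14$. Hence $b_1 > d_1+d_5$. Moreover $2d_2 \geq b_1 \geq g-3$, so $d_2 > 2$, and \eqref{bsum} and \eqref{int} give $b_2 \geq d_2+d_4+d_5-2 > 2d_5$.

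Let $\N$ be the ideal generated by the $y_i$ with $d_i > d_5$. We have shown that $Q_1 \in \N^2$ and $Q_2 \in \N$. So $\oZ$ is singular along the nonempty linear space defined by $\N$. As $\N$ is $G$-stable, this space is defined over $k(t)$, and therefore it contains a bad point. By Lemma \ref{bad} we have $d_i = e_i$ for $i \leq 4$ and $d_5 = 0$, and we can take $y_5 = x$.

The variable $x$ does not occur in $Q_1$. If it occurs in $Q_2$, then $b_2 \leq e_1$, and \eqref{bsum} and \eqref{int} give
\[ e_3+e_4 \leq e_2+2, \qquad e_2+e_4 \leq e_1+2. \]
Adding these, we get $3e_4 \leq e_1+4$, and \eqref{ebounds} gives $g \leq 13$. So $x$ occurs in neither equation, and Lemma \ref{cone} applies to the algebra generated by $\A_1^{\geq 1}$.
\end{proof}

\section{The case $\phi = 1$}
\label{case1}

\begin{prop}
\label{phi1}
If $\phi = 1$ and $g \geq 9$, then $X$ is a cone over $S$.
\end{prop}

\begin{proof}
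In Lemma \ref{normal} we have $v = 0$ and $a = g-1$, and $E+E_0$ is nef. By Lemma \ref{adm}(i), Section \ref{extend} applies to $E$. Write $\B_1 = \O(e_1) \oplus \O(e_2)$ and $\A_1 = \bigoplus_{i=1}^3 \O(d_i)$, with nonincreasing degrees. Then $\sum d_i = 2g-2$ and $e_1 \leq H.(E+E_0) = g$. Let $y_i$ span $\O(d_i)$, and give $y_i$ the {\it weight} $d_i$.

By Lemma \ref{bpf} we have a finite flat double cover $Y \to \PP(\B_1)$, whose generic fiber over $\PP^1$ has genus one. So, locally on $\PP^1$, the algebra $\bigoplus\B_n$ is free over $\Sym\B_1$ with generators in degrees $0$ and $2$. By \eqref{AB} the same holds for $\bigoplus\A_n$ over $\Sym\A_1$. By \eqref{rkdeg} we get an exact sequence
\begin{equation}
\label{zseq}
0 \longrightarrow \Sym^2\A_1 \longrightarrow \A_2 \longrightarrow \O(c) \longrightarrow 0, \qquad c = 2g-4.
\end{equation}

We claim that it splits. If $p \neq 2$ the trace gives a splitting. Let $p = 2$, and lift $1$ to sections $z_1, z_2$ of $\A_2(-c)$ on the two standard charts of $\PP^1$. They satisfy unique relations $z_i^2+\alpha_iz_i+\beta_i = 0$ over $\Sym\A_1$. Setting $s = z_1-z_2$, we find that $\alpha_1 = \alpha_2$ is a global section $\alpha$ of $\Sym^2\A_1(-c)$ and that
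\[ s^2+\alpha s = \beta_2-\beta_1. \]
Write $s = \sum s_m m$, summing over the quadratic monomials $m$. After changing the $z_i$ we can assume that each nonzero $s_m$ has nonzero cohomology class. Then the monomials of $s$ have weight less than $c$, while those of $\alpha$ have weight at least $c$. Suppose that $s \neq 0$ and let $m$ be a monomial of least weight in $s$. Then $m^2$ does not occur in $\alpha s$, so $s_m^2$ is a coboundary. This is impossible, since squaring $H^1(\PP^1,\O(j)) \to H^1(\PP^1,\O(2j))$ is injective. Hence $s = 0$ and \eqref{zseq} splits.

It follows that $A' = k(u)[y_1,y_2,y_3,z]/(z^2+\alpha z+\beta)$. Here $\alpha$ is a quadratic form whose monomials have weight at least $c$, and $\beta$ is a quartic form whose monomials have weight at least $2c$. From $3d_3 \leq 2g-2$ we get
\[ 2d_3 < c, \qquad d_1+3d_3 \leq 2g-2+d_3 < 2c. \]
Let $\N$ be the ideal generated by the $y_i$ with $d_i > d_3$. Then $\alpha \in \N$ and $\beta \in \N^2$, so $\oZ$ is singular along the locus defined by $(\N,z)$. This ideal is generated by $\A_1^{\geq d_3+1}$ and $\A_2^{\geq c}$, so it is $G$-stable. The quotient of $A'$ by it is a polynomial ring in a nonempty set of variables of degree one. Hence the locus descends to a projective space over $k(t)$, and it contains a bad point.

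By Lemma \ref{bad} we have $(d_1,d_2,d_3) = (e_1,e_2,0)$ and we can take $y_3 = x$. As $g \geq 9$, we have $e_1 < c$ and $3e_1 \leq 3g < 2c$. So $x$ occurs neither in $\alpha$ nor in $\beta$, and Lemma \ref{cone} applies to the algebra generated by $\A_1^{\geq 1}$ and $\A_2^{\geq c}$.
\end{proof}

\section{Main theorem and threefolds of genus 16 and 17}
\label{proofs}

\begin{proof}[Proof of Theorem {\rm \ref{main}}]
If $\phi \leq 2$ we apply Propositions \ref{phi2} and \ref{phi1}. If $\phi \geq 3$ and $g \leq 13$, then $\phi^2 \leq 24$ and all the assertions hold. If $\phi \geq 3$ and $g \geq 14$, then Propositions \ref{key} and \ref{lattice} and Lemma \ref{van} leave only the two exceptions of Proposition \ref{lattice}, where $(\phi,g) = (3,16)$ or $(4,17)$.
\end{proof}

\begin{proof}[Proof of Proposition {\rm \ref{top}}]
We have just proved (a) and (b). Let $p \neq 2$, so that $Y$ is a K3 surface and $G$ is generated by a free involution $\iota$. Set $n = 2$ in case (a) and $n = 0$ in case (b).

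The bundle $nE+R+K_S$ is trivial on $R$ and $H^1(nE+K_S) = 0$, so it has a section $y$ without zeros on $R$. Let $u_0, u_1, r$ be nonzero sections of $E$, $E+K_S$ and $R$. On $Y$ these four sections are the Cox coordinates of an equivariant morphism $h : Y \to \FF_n$, where $\iota$ acts by $(u_0,u_1,r,y) \mapsto (u_0,-u_1,r,-y)$. The morphism has degree two, and it is finite because $H$ is a pull-back from $\FF_n$. So $Y$ is given by an equation $z^2 = \beta(u_0,u_1,r,y)$, where $z$ spans the trace zero part of $H^0(-h^*K_{\FF_n})$. The point $u_1 = r = 0$ of $\FF_n$ is fixed. As $\iota$ is free, $\beta$ does not vanish there and $\iota^*z = -z$.

The bundle $h^*T_{\FF_n}$ is an extension of $\pi^*(2E)$ by $\pi^*(nE+2R)$. The classes
\[ H-2E, \qquad H-nE-2R, \qquad H-(n+2)E-2R \]
are nef and big. By the first two and Lemma \ref{maps}, $h$ extends equivariantly to $\hV$, and with it $u_0, u_1, r, y$. By the third, $z$ extends uniquely. As $H^1(Y,-mH) = 0$ for $m \geq 1$, the bundle $H$ is a pull-back from $\FF_n$ on $\hV$ too. Now $z^2-\beta$ is divisible by $x$, and the quotient is determined by its restriction to $Y$, which lies in $H^0(Y,\frac n2\pi^*R) = k\,r^{n/2}$. Hence
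\[ z^2-\beta = c\,x\,r^{n/2} \quad \mbox{for some } c \in k. \]

Consider the quotient of $k[u_0,u_1,r,y,z,x]$ by this relation, and its subring of elements whose degree is a multiple of $H$. This subring maps to $\Gamma_V$. By \eqref{modx} the map is an isomorphism modulo $x$, hence an isomorphism. If $c = 0$, taking invariants shows that $X$ is a cone. So we can assume that $c = 1$.

If $n = 0$ we eliminate $x$, and $\Proj\Gamma_V$ is the anticanonical cone over $\PP^1 \times \PP^1$. If $n = 2$ we write $\beta = \beta_0y^4+r\beta'$, where $\beta_0 \in k^*$ and $\beta'$ is invariant. After replacing $x$ with $x+\beta'$ and rescaling $y$, the relation becomes
\[ z^2-y^4 = xr. \]
In both cases $\iota$ changes the signs of $u_1, y, z$ and fixes the other variables. Therefore $X = (\Proj\Gamma_V)/\iota$ depends only on $n$.
\end{proof}

\section{Enriques-Fano threefolds of every possible genus}
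\label{new}

\begin{lemma}
\label{blow}
Let $W$ be a normal projective rational threefold containing an Enriques surface $S$ in its smooth locus. Let $D \geq 0$ be a divisor on $S$ such that $H = N_{S/W}(-D)$ is ample. Then $S$ lies on a rational Enriques-Fano threefold with normal bundle $H$.
\end{lemma}

\begin{proof}
On the blow-up of $W$ along the subscheme $D$, the strict transform of $S$ is a Cartier divisor isomorphic to $S$, with normal bundle $H$. An effective Cartier divisor with ample normal bundle on a complete variety becomes ample under a birational morphism that is an isomorphism near the divisor \cite[Thm.III.4.2]{ha}. Let $X$ be the normalization of the target. It is rational. A cone over $S$ is not rational, being birational to $S \times \PP^1$, where $(\Omega^2)^{\otimes 2}$ has a nonzero section.
\end{proof}

\begin{proof}[Proof of Proposition {\rm \ref{examples}}]
For $n \in \{0,2\}$ and $\kappa \in \{0,1\}$ consider the vectors
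\[ \begin{array}{lll}
\rho_1 = (1,1,\kappa), & \rho_3 = (0,1,\kappa), & \rho_5 = (0,0,1), \\
\rho_2 = (-1,n-1,\kappa), & \rho_4 = (0,-1,\kappa), & \rho_6 = (0,0,-1),
\end{array} \]
and the fan whose eight maximal cones are spanned by one vector from each column. Let $D_i$ be the toric divisors. In the lattice $\ZZ^3$ the fan defines a $\PP^1$-bundle $\widetilde{W}$ over $\FF_n$, with nef anticanonical class. If $\kappa = 0$, it is $\FF_n \times \PP^1$ and $(-K)^3 = 48$. If $\kappa = 1$, it is $\PP(\O \oplus \omega_{\FF_n}^{-1})$, $-K \sim 2D_6$ and $(-K)^3 = 64$.

Let $W = \widetilde{W}/\mu_2$ be the toric variety of the same fan in the lattice $\ZZ^3+\ZZ\cdot\frac12(1,0,1)$. Its character lattice is $M = \{m \in \ZZ^3 : m_1+m_3 \mbox{ even}\}$. The generators of each maximal cone have sum congruent to $(1,0,1)$ modulo $2$. So $W$ is smooth except at the eight fixed points. For the same reason no vertex of the polytope $\Pi = \{m : \langle m,\rho_i \rangle \geq -1 \mbox{ for all } i\}$ lies in $M$. Hence $\Pi-(1,0,0)$ has its vertices in $M$, and it defines the base-point free and big Cartier divisor
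\[ L = -K_W+D_1-D_2. \]
The class $K_W+L = D_1-D_2$ has order exactly two.

The lattice points of each face of $\Pi-(1,0,0)$ affinely generate the lattice of that face. This is automatic in dimension at most two. For the whole polytope, use the facet $m_3 = 1$ and the origin. By Bertini's theorem for embedded varieties, applied to the tori of the faces, a general $S \in |L|$ is transverse to all orbits and misses the fixed points. So $S$ is smooth and $K_S \equiv 0$. By toric vanishing, which holds in all characteristics \cite{mu}, we have $H^i(W,-L) = 0$ for $i \leq 2$. Also $H^3(W,-L) = H^0(K_W+L)^* = 0$. Thus $S$ is connected with $h^1(\O_S) = h^2(\O_S) = 0$, that is, $S$ is an Enriques surface.

Let $E$, $R$ and $E'$ be the restrictions to $S$ of $D_1$, $D_3$ and $D_5$. They are effective, $E$ and $E'$ are nef, and
\[ E^2 = 0, \quad E.R = 1, \quad R^2 = -n, \quad L_{|S} \equiv \begin{cases} (2n+4)E+4R & \mbox{if } \kappa = 1, \\ (n+2)E+2R+2E' & \mbox{if } \kappa = 0. \end{cases} \]
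When $\kappa = 1$ the surface $S$ is disjoint from $D_5$. So a curve on $S$ of $L$-degree zero must lie over the $(-2)$-curve of $\FF_2$. Hence $L_{|S}$ is ample if $n = 0$. If $n = 2$, the smooth curve $R$ has $L.R = 0$ and $R^2 = -2$, so it is a single $(-2)$-curve, and it is the only curve of $L$-degree zero on $S$. We now apply Lemma \ref{blow} to the following ample classes.

\smallskip
(i) $(\kappa,n) = (1,0)$ and $H \equiv b(E+R)$ with $b = 1, 3, 4$. This gives $g = 2, 10, 17$.

(ii) $(\kappa,n) = (1,2)$ and $H \equiv aE+bR$ with $1 \leq b \leq 3$ and $2b < a \leq 8$. Here $D = (8-a)E+(4-b)R$, and $H \equiv \frac b4L_{|S}+(a-2b)E$ is ample. The genus is $1+b(a-b)$. We get $g = 3, \ldots, 8$ for $b = 1$, $g = 7, 9, 11, 13$ for $b = 2$, and $g = 13, 16$ for $b = 3$.

(iii) $(\kappa,n) = (0,2)$ and $H = L_{|S}-R \equiv \frac12L_{|S}+2E+E'$. Then $H^2 = 22$ and $g = 12$.
\smallskip

Finally, the examples with $a = 8$ in (ii) and with $b = 4$ in (i) have $H.E = b$ and $g = 17-(4-b)^2$. By Theorem \ref{main} they have $\phi = b$.
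\end{proof}

\begin{proof}[Proof of Corollary {\rm \ref{embedded}}]
The threefold is smooth along $S$, so $S$ is an ample Cartier divisor on its normalization. If the normalization is a cone over $S$, then $X$ is the union of the lines joining $S$ to the image of the vertex. Otherwise Theorem \ref{main} applies.

Conversely, take the example of genus $17$ above. Since $\phi = 4$, the ample bundle $H$ is very ample on $S$ \cite[Thm.4.6.1]{cd}. All its sections extend to the threefold, as $H^1(S,nH) = 0$ for every $n \in \ZZ$. So $|H|$ defines a finite morphism to $\PP^{17}$ that is an embedding near $S$. Its image is rational, hence not a cone over its hyperplane section $S$.
\end{proof}

\end{document}
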